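\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\wick}[1]{{:}#1{:}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf The onset of oscillations in a planar Ising model with dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-dimensional Ising model with Kac interaction of range $1/\g$ and with dissipation of strength $\alpha$ in the local fields. The dynamics is not reversible and its steady state is not explicit. We prove that near the onset of collective oscillations the stationary process, observed in a rotating frame, converges to the reversible dynamics of the $O(2)$-symmetric Euclidean $\Phi^4_2$ field. This holds whenever $\alpha\gg\g^4$. Thus even a vanishing dissipation replaces the scalar field theory of the Ising model by a two-component one, and both detailed balance and a continuous symmetry emerge in the limit.
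\end{abstract}

\section{Introduction}

The critical behavior of a reversible spin system with weak, long but finite range interaction is described by a field theory. For the Glauber dynamics of the planar Ising--Kac model, Mourrat and Weber \cite{MW} proved that the rescaled magnetization converges, on bounded time intervals, to the solution of
\begin{equation}\label{scalar}
\partial_tX=\Delta X+AX-\tfrac13\wick{X^3}+\sqrt2\,\xi ,
\end{equation}
where $\xi$ is space-time white noise and the colons denote Wick ordering. Hairer and Iberti \cite{HI} then showed, using correlation inequalities, that the Gibbs measures converge to the scalar $\Phi^4_2$ measure. See \cite{SW,GMW} for other reversible models and for dimension three.

Dai Pra, Fischer and Regoli \cite{DFR} modified the Glauber dynamics by letting the local fields decay at a rate $\alpha>0$ between spin flips. With mean field interaction, and without additional noise, the magnetization $m$ and the field $\lambda$ obey in the thermodynamic limit
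\begin{equation}\label{mf}
\dot m=-2(m+\tanh\lambda),\qquad \dot\lambda=2\beta(m+\tanh\lambda)-\alpha\lambda .
\end{equation}
The ferromagnetic transition is replaced by a Hopf bifurcation at $\beta_c=1+\alpha/2$, beyond which \eqref{mf} has an attracting limit cycle. The critical fluctuations of the mean field model were analyzed in \cite{DT,CK}.

Much less is known when the spins live on a lattice. Cerf, Dai Pra, Formentin and Tovazzi \cite{CDFT} found rhythmic behavior in the one-dimensional nearest neighbor model, in a joint limit of low temperature and large volume. Lattice systems with time-periodic laws are constructed in \cite{JK,KJ}, starting from a Gibbs measure that already has a continuous symmetry. The dissipative Ising model has no such symmetry. It is also neither reversible nor attractive, and no formula for its steady state is known.

Physicists have nevertheless made a precise prediction about the onset of oscillations in such systems. Renormalization group calculations for noisy oscillators \cite{RPJ} and for driven condensates \cite{SHAD} indicate that, in a frame rotating at the Hopf frequency, the transition looks like that of an \emph{equilibrium} model with $O(2)$ symmetry. Simulations of the nonreciprocal Ising model in three dimensions support this picture \cite{AFMSV}.

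The aim of this paper is to prove this prediction, at the level of the critical scaling limit, for the model of \cite{DFR} with Kac interaction in two dimensions. We show that the steady state converges to the $O(2)$ $\Phi^4_2$ measure and that the stationary dynamics converges to the corresponding reversible Langevin dynamics. The dissipation may be fixed, or may vanish at any rate $\alpha\gg\g^4$, where $1/\g$ is the range. The critical window lies above $\beta_c$ by an explicit amount of order $\g^2\log(1/\g)$. Our estimates are uniform in the volume, so they also bound the amplitude of every translation-invariant time-periodic state on $\Z^2$ in this window. We know of no earlier derivation of an interacting Euclidean field from the steady state of a non-reversible spin system.

A limit theorem on bounded time intervals would not identify the steady state, so we work directly in stationarity. We subtract a linear process, following Da Prato and Debussche \cite{DD} and \cite{MW}. We control the remainder by a stationary energy balance, as is done for stochastic quantization equations in \cite{AK,GH,SSZZ}. The energy is a spatial version of the Lyapunov function of \cite{DFR}. The fast rotation does not change it, and as a result we only need \emph{equal-time} estimates on the linear process, which do not depend on $\alpha$.

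Section 2 contains the model and the results. The a priori bounds are proved in Section 3 and the limit is taken in Section 4. Section 5 lists what remains open. Some facts on the limiting equation are collected in the Appendix.

\section{Microscopic and critical evolutions}

\subsection{The microscopic model}

Let $\Lambda$ be $(\Z/L\Z)^2$ or $\Z^2$. Fix a nonnegative radial function $\mathcal J\in C_c^\infty(\R^2)$ with $\int\mathcal J=1$ and $\int x_1^2\mathcal J=2$. For small $\g>0$, let $J$ be convolution on $\Lambda$ with the probability kernel proportional to $\mathcal J(\g x)$.

Each site carries a spin $s_x\in\{-1,1\}$ and a field $\lambda_x\in\R$, and $m=Js$ is the local magnetization. The spin $s_x$ flips at rate $1+\tanh(s_x\lambda_x)$, while
\begin{equation}\label{model}
\mathrm d\lambda_x=-\alpha\lambda_x\dd t-\beta\dd m_x ,\qquad \alpha,\beta>0 .
\end{equation}
This is the model of \cite{DFR} without Brownian noise, with $J$ in place of the uniform average. The rates are bounded and the range is finite, so the usual graphical construction applies on $\Z^2$.

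We have $\mathrm ds_x=-2(s_x+\tanh\lambda_x)\dd t+\mathrm dM_x$, where the martingales $M_x$ have no common jumps and $\mathrm d\langle M_x\rangle=4(1+s_x\tanh\lambda_x)\dd t$. Set
\[
\beta_c=1+\alpha/2,\qquad \omega=\sqrt{2\alpha},\qquad v=\sqrt{2/\alpha}\,(\lambda+\beta m).
\]
Then
\begin{equation}\label{lienard}
\mathrm d\lambda=(\omega v-2\beta_c\lambda+2\beta J\tanh\lambda)\dd t-\beta J\dd M,\qquad \mathrm dv=-\omega\lambda\dd t .
\end{equation}

By a \emph{stationary state} we mean an invariant law that is also translation invariant. The quantity $\lambda+\beta m$ relaxes towards $\beta m$ at rate $\alpha$. Hence stationary states exist by compactness, and they satisfy $|\lambda_x|\le2\beta$.

\begin{rem}
On the torus there is only one invariant law. Indeed, two copies of the process have the same spins at time $1$ with positive probability. As long as their spins agree, their fields differ by $O(e^{-\alpha t})$. So they can be coupled to have, with positive probability, the same spins forever after. By the ergodic theorem any two ergodic invariant laws coincide.
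\end{rem}

\subsection{The critical equation}

Put $\e=\g\sqrt{\beta_c}$ and $a=\e\g$. We give the lattice the mesh $a$, and so regard it as a subset of $\T=\R^2/\ell\Z^2$, where $\ell=La\in(0,\infty]$ is kept fixed. For $\ell=\infty$ this means $\T=\R^2$, and for $\ell<\infty$ we let $\g\to0$ along values for which $L$ is an integer. The range of $J$ is now of order $\e$. A lattice field $f$ is identified with the distribution $(f,\varphi)=a^2\sum_xf(x)\varphi(x)$.

We write $\int\mathrm dk$ for the integral over the Brillouin zone, normalized as $\ell^{-2}\sum_k$ or $(2\pi)^{-2}\int$. By Poisson summation and Taylor's formula, the symbol of $J$ satisfies
\begin{equation}\label{symbol}
|\hat J(k)|\le C(1+\e|k|)^{-3},\qquad 1-|\hat J(k)|\ge C^{-1}\min(1,\e^2|k|^2),\qquad \e^{-2}(1-\hat J(k))\to|k|^2 .
\end{equation}
Let $Q=1+\e^{-2}(1-J)$, with symbol $q(k)$. We fix $A\in\R$ and choose
\begin{equation}\label{window}
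\beta=\beta_c\bigl(1+\e^2(c+A)\bigr),\qquad c=\int\frac{\hat J(k)^2}{q(k)}\dd k=\frac1{2\pi}\log\frac1\g+O(1).
\end{equation}

From now on $t$ is macroscopic time, equal to $2\beta_c\e^2$ times microscopic time. Define
\[
X=\lambda/\e,\qquad V=v/\e,\qquad W=-\beta M/\e,\qquad \Omega=\frac{\omega}{2\beta_c\e^2},
\]
\[
T(u)=\e^{-1}\tanh(\e u),\qquad N(u)=\e^{-2}(u-T(u)).
\]
Then \eqref{lienard} becomes, without approximation,
\begin{equation}\label{exact}
\mathrm dX=\bigl[\Omega V-\e^{-2}(1-J)X+JF\bigr]\dd t+J\dd W,\qquad \mathrm dV=-\Omega X\dd t,
\end{equation}
where $F=(c+A)T(X)-N(X)$ and
\begin{equation}\label{bracket}
\mathrm d\langle W_x\rangle=2a^{-2}(1+e_x)\dd t,\qquad |e_x|\le C(|\lambda_x|+\e^2c).
\end{equation}

We first proceed formally. Since $T(u)\approx u$ and $N(u)\approx u^3/3$, the system \eqref{exact} is close to the renormalized oscillator equation
\begin{equation}\label{vdp}
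\partial_tX=\Omega V+\Delta X+AX-\tfrac13\wick{X^3}+\sqrt2\,\xi,\qquad \partial_tV=-\Omega X .
\end{equation}
For $\Omega=0$ this is \eqref{scalar}. For bounded $\alpha$, we have $\Omega\to\infty$ exactly when $\alpha\gg\g^4$. In that case we remove the rotation by setting
\[
\Psi_\g(t)=e^{i\Omega t}\bigl(X(t)+iV(t)\bigr).
\]
If $X=\Re(e^{-i\theta}\Psi)$, the averages over $\theta$ of $e^{i\theta}X$ and $e^{i\theta}X^3$ are $\frac12\Psi$ and $\frac38|\Psi|^2\Psi$. This leads to
\begin{equation}\label{limit}
\mathrm d\Psi=\tfrac12\Bigl(\Delta\Psi+A\Psi-\tfrac14\wick{|\Psi|^2\Psi}\Bigr)\dd t+\mathrm dB ,
\end{equation}
where the real and imaginary parts of $B$ are independent cylindrical Wiener processes.

We now give \eqref{limit} a precise meaning. Fix a smooth, even, compactly supported probability density $\rho$, and let $\Pi_K$ be convolution with $K^2\rho(K\,\cdot)$. Let $G$ be the centered real Gaussian field on $\T$ with covariance $(1-\Delta)^{-1}$, and put $c_K=\E(\Pi_KG(0))^2=O(\log K)$. A \emph{stationary solution} of \eqref{limit} is a process $\Psi=\Psi_0+\Psi_1$ with the following properties.
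\begin{itemize}
\item The pair $(\Psi_0,\Psi_1)$ is stationary in time and adapted to a filtration for which $B$ is a Wiener process.
\item $\mathrm d\Psi_0=\frac12(\Delta-1)\Psi_0\dd t+\mathrm dB$, and $\Psi_1$ belongs locally to $L^2_tH^1_x\cap L^4_{t,x}$.
\item Equation \eqref{limit} holds in the sense of distributions, with $\wick{|\Psi|^2\Psi}=\lim_{K\to\infty}(|\Pi_K\Psi|^2-4c_K)\Pi_K\Psi$.
\end{itemize}
For $\ell<\infty$, the $O(2)$ $\Phi^4_2$ measure is
\begin{equation}\label{mu}
\mu(\mathrm d\Psi)=\frac1Z\exp\Bigl(\int_\T\frac{A+1}2\wick{|\Psi|^2}-\frac1{16}\wick{|\Psi|^4}\Bigr)\mu_0(\mathrm d\Psi),
\end{equation}
where $\mu_0$ is the law of $G_1+iG_2$ for two independent copies of $G$.

\begin{theorem}\label{main}
Fix $A\in\R$, $\ell\in(0,\infty]$ and $\alpha_0>0$. Let $\alpha=\alpha_\g\in(0,\alpha_0]$ satisfy $\alpha_\g/\g^4\to\infty$, let $\beta$ be given by \eqref{window}, and start the spin system from a stationary state.
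\begin{itemize}
\item[(i)] As $\g\to0$, the processes $\Psi_\g$ are tight in the Skorokhod space $D([0,\infty);H^{-5}_{\rm loc}(\T))$, and every limit point is a stationary solution of \eqref{limit}.
\item[(ii)] If $\ell<\infty$, then $\Psi_\g$ converges in law to the reversible solution of \eqref{limit} with marginal $\mu$. In particular, the law of $(\lambda+iv)/\e$ in the steady state converges to $\mu$.
\end{itemize}
\end{theorem}

The limit does not depend on $\alpha$. The magnetization is recovered from the identity
\[
\g^{-1}m(t)=-(\beta_c/\beta)\,\Re\bigl(e^{i\vartheta-i\Omega t}\Psi_\g(t)\bigr),\qquad \vartheta=\arg(1+i\omega/2).
\]
So it oscillates at the Hopf frequency, with a complex amplitude that evolves by \eqref{limit}. At a fixed time, $\g^{-1}m$ converges to one component of the field \eqref{mu}.

The second result concerns the infinite system at a fixed value of $\g$.

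\begin{theorem}\label{amplitude}
Fix $A$ and $\alpha_0$. There are $C,\g_0>0$ such that the following holds for $\g<\g_0$, $\alpha\in(0,\alpha_0]$ and $\beta$ as in \eqref{window}. If the system on $\Z^2$ has a translation-invariant law $\nu_t$ that is periodic in time, with period $P$, then
\[
\frac1P\int_0^P|\nu_t(s_0)|\dd t\le C\g .
\]
\end{theorem}

For fixed $\alpha$ and the same $\beta$, the limit cycle of \eqref{mf} has amplitude of order $\sqrt{\beta-\beta_c}\asymp\g\sqrt{\log(1/\g)}$. The mean field oscillation is therefore suppressed throughout the window.

\section{Bounds in the stationary state}

In this section $\alpha\in(0,\alpha_0]$ is arbitrary, $\g$ is small, and the process is stationary and defined for all $t\in\R$. Every field below is invariant in law under shifts of time and space, and $\|f\|_p$ is the $L^p$ norm of the random variable $f(0,0)$. Constants implicit in $\lesssim$ may depend on $A,\ell,\alpha_0,\mathcal J$, on the order of a moment and on the support of a test function. They never depend on $\g$ or $\alpha$.

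\subsection{The linear part}

Let $(X_0,V_0)$ be the stationary solution of
\begin{equation}\label{linear}
\mathrm dX_0=(\Omega V_0-QX_0)\dd t+J\dd W,\qquad \mathrm dV_0=-\Omega X_0\dd t,
\end{equation}
driven by the same martingale $W$ as \eqref{exact}. Explicitly,
\[
X_0(t,x)=a^2\sum_y\int_{-\infty}^tp_{t-r}(x-y)\dd W_y(r),\qquad
\hat p_t=\hat J\,(e^{t\mathsf A})_{11},\qquad
\mathsf A=\begin{pmatrix}-q&\Omega\\-\Omega&0\end{pmatrix},
\]
and $V_0$ is given by the same formula with the entry $(e^{t\mathsf A})_{21}$. The matrix $\mathsf A$ is stable and $\mathsf A+\mathsf A^{\top}=-2q\,\mathrm{diag}(1,0)$. Therefore $|e^{t\mathsf A}|\le1$ and
\[
2q\int_0^\infty(e^{t\mathsf A})_{j1}^2\dd t=1,\qquad j=1,2,
\]
whatever the value of $\Omega>0$. It follows that
\begin{equation}\label{cov}
2a^2\sum_y\int_0^\infty p_t(x-y)p_t(x'-y)\dd t=\Gamma(x-x'),\qquad \hat\Gamma=\hat J^2/q,\qquad \Gamma(0)=c .
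\end{equation}
By \eqref{symbol}, $\hat\Gamma(k)\lesssim(1+|k|^2)^{-1}$ and $|p_t|\lesssim\e^{-2}$. The second bound shows that the jumps of the stochastic integral above are $O(\e)$. Since $e_x$ is bounded, the Burkholder inequality gives
\begin{equation}\label{crude}
\|X_0\|_p+\|V_0\|_p\lesssim\sqrt c\quad(p<\infty),\qquad
\E(X_0,\varphi)^2+\E(V_0,\varphi)^2\lesssim\|\varphi\|_\infty^2 .
\end{equation}

The Wick powers of $X_0$ are
\[
H_1=X_0,\qquad H_2=X_0^2-c,\qquad H_3=X_0^3-3cX_0 .
\]
To measure them, let $S_\delta$ be the heat semigroup of the lattice $a\Z^2$ at time $\delta^2$, and set
\[
\|\Xi\|_*=\e^{1/6}\|\Xi\|_6+\sup_{\e\le\delta\le1}\delta^{1/6}\|S_\delta\Xi\|_6 .
\]

\begin{lemma}\label{pair}
Let $r\ge6/5$ and $1/\tilde r=1/r+1/6$. Suppose that $\|f\|_r\le b$ and that $\|f(\cdot+h)-f\|_r\le b(|h|+\e)^{1/3}$ for all lattice vectors $h$. Then, for $\varphi\in C_c^\infty$,
\[
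\|(f\Xi,\varphi)\|_{\tilde r}\lesssim b\,\|\varphi\|_{C^1}\|\Xi\|_* .
\]
In particular $|\E[f(0)\Xi(0)]|\lesssim b\|\Xi\|_*$.
\end{lemma}

\begin{proof}
Let $\delta_j=2^j\e$ and choose $n$ with $\delta_n\in(\frac12,1]$. By the semigroup property,
\[
1=(1-S_{\delta_0})+\sum_{j<n}(1-S_{\sqrt3\delta_j})S_{\delta_j}+S_{\delta_n}.
\]
Apply this to $\Xi$, and move each factor $1-S$ onto $\varphi f$ by symmetry. For $\delta\ge\e$, the hypothesis gives
\[
a^2\sum_x\|(1-S_\delta)(\varphi f)(x)\|_r\lesssim b\|\varphi\|_{C^1}\delta^{1/3}.
\]
H\"older's inequality at each site bounds the total by a constant times $b\|\varphi\|_{C^1}\|\Xi\|_*(1+\sum_j\delta_j^{1/6})$. The last assertion follows by taking expectations.
\end{proof}

\subsection{The energy balance}

Let $U=X-X_0$ and $R=V-V_0$. These fields are absolutely continuous in time, and
\begin{equation}\label{rem}
\dot U=\Omega R+Y,\qquad \dot R=-\Omega U,\qquad Y=-\e^{-2}(1-J)U+X_0+JF .
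\end{equation}
We expand $F$ around $U$. The function $T$ is $1$-Lipschitz, $|T(u)|\le\min(|u|,1/\e)$, and
\[
T'=1-\e^2T^2,\quad N'=T^2,\quad N''=2T(1-\e^2T^2),\quad N'''=2+O(\e^2T^2),\quad N''''=O(\e).
\]
Taylor's formula therefore gives
\begin{equation}\label{expand}
F=-N(U)+A\bigl(T(U)+H_1\bigr)-T(U)^2H_1-T(U)H_2-\tfrac13H_3+\mathcal E,
\end{equation}
with $|\mathcal E|\lesssim\e(c+X_0^2)(U^2+X_0^2)$. By \eqref{crude}, $\|\mathcal E\|_{4/3}\lesssim\e c^2(1+\|U\|_4^2)$.

Let $\sigma_U$ be the spectral measure of $U$, so that $\E[U(x)U(0)]=\int e^{ik\cdot x}\sigma_U(\mathrm dk)$, and define
\[
D=\E U^4+\int\min(|k|^2,\e^{-2})\,\sigma_U(\mathrm dk).
\]
This quantity is finite, because $|X|\le2\beta/\e$. From its definition, and by interpolation between $L^2$ and $L^4$,
\begin{equation}\label{shift}
\|U(\cdot+h)-U\|_2\lesssim(|h|+\e)D^{1/2},\qquad \|U(\cdot+h)-U\|_3\lesssim(|h|+\e)^{1/3}D^{1/3}.
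\end{equation}
The fields $JU$ and $T(U)$ satisfy the same bounds.

\begin{proposition}\label{energy}
We have $D\lesssim\bigl(1+\max_{n\le3}\|H_n\|_*\bigr)^6$.
\end{proposition}

\begin{proof}
By stationarity $\E[U^2+R^2]$ is constant in time. The terms containing $\Omega$ cancel in its derivative, so $\E[UY]=0$. Since $J$ is symmetric, this reads
\begin{equation}\label{balance}
\e^{-2}\E\bigl[U^2-JU\cdot T(U)\bigr]=\E[UH_1]+\E\bigl[JU\cdot(F+N(U))\bigr].
\end{equation}
The left side is at least
\[
\frac1{2\e^2}\E\bigl[U^2-(JU)^2\bigr]+\frac1{2\e^2}\E\bigl[U^2-T(U)^2\bigr].
\]
By \eqref{symbol}, the first term controls the spectral integral in $D$. On the event $|X_0|\le1/\e$ we have $\e|U|\le2\beta+1$, and hence $\e^{-2}(U^2-T(U)^2)\gtrsim U^4$. On its complement we have $U^4\lesssim X_0^4\le\e^2X_0^6$, which has expectation $o(1)$. So the left side of \eqref{balance} is at least $D/C-o(1)$.

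On the right side we insert \eqref{expand}. The term $A\,\E[JU\cdot T(U)]$ is $O(D^{1/2})$, and the term with $\mathcal E$ is $O((1+D)^{3/4})$. Each remaining term is a multiple of some $\E[fH_n]$, where $f$ is one of
\[
U,\qquad JU,\qquad JU\cdot T(U),\qquad JU\cdot T(U)^2 .
\]
In an increment of $f$, we bound one factor in $L^3$ by \eqref{shift} and the others in $L^4$. This shows that Lemma \ref{pair} applies with $r=6/5$ and $b\lesssim(1+D)^{5/6}$. Thus
\[
D\lesssim(1+D)^{5/6}\bigl(1+\max_n\|H_n\|_*\bigr),
\]
which proves the claim.
\end{proof}

Already \eqref{crude} gives $\|H_n\|_*\lesssim c^{3/2}$, and so $D\lesssim c^9$. We obtain a first bound on the fields, and through \eqref{bracket} a bound on the noise:
\begin{equation}\label{small}
\|\lambda\|_4\lesssim\e c^3,\qquad \|e\|_2\lesssim\e c^3 .
\end{equation}
The second inequality says that the intensity of $W$ is almost deterministic. We use it to remove the logarithms from the bound on $D$.

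\subsection{Gaussian comparison}

Let $H_n^K$ be defined like $H_n$, with $\Pi_KX_0$ in place of $X_0$ and $c_K$ in place of $c$.

\begin{lemma}\label{wicklemma}
For $n=1,2,3$ we have $\|H_n\|_*\lesssim1$. Moreover, for $K\ge2$,
\[
\limsup_{\g\to0}\|H_n^K\|_6\lesssim(\log K)^{3/2},\qquad\text{and}\qquad
\lim_{K\to\infty}\limsup_{\g\to0}\|H_n-H_n^K\|_*=0 .
\]
\end{lemma}

\begin{proof}
Let $G_\g$ be the centered Gaussian lattice field with covariance $\Gamma$. We first show that for each $j$ there is $C_j$ such that, uniformly in the sites $x_1,\dots,x_j$,
\begin{equation}\label{moments}
\Bigl|\E\prod_{i\le j}X_0(0,x_i)-\E\prod_{i\le j}G_\g(x_i)\Bigr|\le C_j\,\e\,c^{C_j}.
\end{equation}
For $t\le0$, consider the martingales and the deterministic functions
\[
Z_i(t)=a^2\sum_y\int_{-\infty}^tp_{-r}(x_i-y)\dd W_y(r),\qquad
\Gamma_{ii'}(t)=2a^2\sum_y\int_{-\infty}^tp_{-r}(x_i-y)p_{-r}(x_{i'}-y)\dd r .
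\]
The $Z_i$ have jumps $O(\e)$ and $L^p$ norms $O(\sqrt c)$. By \eqref{cov} and the Cauchy--Schwarz inequality, $\Gamma_{ii'}$ has total variation at most $c$. It\^o's formula yields
\[
\E\prod_iZ_i(t)=\sum_{i<i'}\int_{-\infty}^t\E\prod_{l\ne i,i'}Z_l(r)\dd\Gamma_{ii'}(r)+O\bigl((\|e\|_2+\e)\,c^{j/2}\bigr).
\]
The error with $\|e\|_2$ comes from dropping $e_y$ in \eqref{bracket}. The error with $\e$ comes from products of three or more jumps. The Gaussian martingales with brackets $\Gamma_{ii'}$ satisfy the same recursion with no error, and their terminal values have the law of $(G_\g(x_i))_i$. So \eqref{moments} follows from \eqref{small} by induction on $j$.

The kernels of $S_\delta$ and $\Pi_K$ have bounded total mass. By \eqref{moments}, replacing $X_0$ with $G_\g$ changes the sixth moments of $S_\delta H_n$, $H_n^K$ and $S_\delta(H_n-H_n^K)$ by $o(1)$, uniformly in $\delta$. Also, $\e^{1/6}\|H_n\|_6\to0$ by \eqref{crude}. It therefore suffices to treat $G_\g$.

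For this field, hypercontractivity reduces sixth moments to second moments. The bound on $H_n^K$ is then immediate, since the variance of $\Pi_KG_\g$ tends to $c_K$. For the other two quantities,
\begin{align*}
\E(S_\delta H_n)^2&=n!\,(S_\delta^2\Gamma^n)(0),\\
\E\bigl(S_\delta(H_n-H_n^K)\bigr)^2&=n!\,S_\delta^2\bigl[\Gamma^n-2(\Pi_K\Gamma)^n+(\Pi_K^2\Gamma)^n\bigr](0)+o(1).
\end{align*}
With respect to the measure $a^2\sum_x$, the kernel of $S_\delta^2$ has $L^{6/5}$ norm $O(\delta^{-1/3})$. Since $\hat\Gamma\lesssim(1+|k|^2)^{-1}$, the Hausdorff--Young inequality shows that $\Gamma$ is bounded in $L^{6n}$. Together with dominated convergence, it also shows that $\Gamma-\Pi_K\Gamma$ and $\Gamma-\Pi_K^2\Gamma$ tend to zero in $L^{6n}$ as $\g\to0$ and then $K\to\infty$. H\"older's inequality completes the proof.
\end{proof}

Proposition \ref{energy} and Lemma \ref{wicklemma} give the main estimate of this section:
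\begin{equation}\label{D}
D\lesssim1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{amplitude}]
Shift the periodic solution by a uniform random time $\tau\in[0,P]$. This produces a stationary state, and we include $\tau$ in every $\sigma$-field of the filtration. Since $W$ is a martingale, $\E[X_0\mid\tau]=0$. By \eqref{D},
\[
\frac1P\int_0^P|\nu_t(\lambda_0)|\dd t=\e\,\E\bigl|\E[U\mid\tau]\bigr|\lesssim\e .
\]
By \eqref{small}, replacing $\lambda_0$ with $\tanh\lambda_0$ costs at most $\E|\lambda_0|^3=o(\e)$. In microscopic time, $\frac{\mathrm d}{\mathrm dt}\nu_t(s_0)=-2\nu_t(s_0)-2\nu_t(\tanh\lambda_0)$. Hence, by periodicity, $-\nu_t(s_0)$ is the convolution of $\nu_t(\tanh\lambda_0)$ with the probability density $2e^{-2t}\mathbf 1_{t>0}$. The claim follows.
\end{proof}

\section{Averaging and proof of Theorem \ref{main}}

We first replace the nonlinearity by a polynomial of the smoothed field,
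\[
F_K=A\,\Pi_KX-\tfrac13\bigl((\Pi_KX)^3-3c_K\Pi_KX\bigr).
\]

\begin{lemma}\label{closure}
For $\varphi\in C_c^\infty$ we have $\|(F,\varphi)\|_{4/3}\lesssim\|\varphi\|_{C^1}$. Moreover, uniformly over test functions that are bounded in $C^1$ and supported in a fixed compact set,
\[
\lim_{K\to\infty}\limsup_{\g\to0}\E\bigl|(F-F_K,\varphi)\bigr|=0 .
\]
\end{lemma}

\begin{proof}
We use \eqref{expand}. By \eqref{D}, $\|N(U)\|_{4/3}\lesssim\|U\|_4^3\lesssim1$ and $\|\mathcal E\|_{4/3}\to0$. By \eqref{shift}, Lemma \ref{pair} applies to $f=1$, $T(U)$ and $T(U)^2$ with $r=12/7$, $\tilde r=4/3$ and $b\lesssim1$. With Lemma \ref{wicklemma} this proves the first assertion.

For the second we make three replacements in \eqref{expand}.
\begin{itemize}
\item We replace $H_n$ by $H_n^K$. The error vanishes in the double limit by Lemmas \ref{pair} and \ref{wicklemma}.
\item We replace $T(U)$ by $U$ and $N(U)$ by $U^3/3$. For fixed $K$ the error is $O(\e)$ in $L^1$, because $|T(u)-u|\lesssim\e u^2$ and $|N(u)-u^3/3|\lesssim\e u^4$.
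\item We replace $U$ by $\Pi_KU$. By \eqref{shift}, $\|U-\Pi_KU\|_3\lesssim K^{-1/3}+o(1)$. So the error in $L^1$ is $O(K^{-1/3}(\log K)^{3/2})$ as $\g\to0$.
\end{itemize}
The resulting expression is $F_K$.
\end{proof}

We now assume $\alpha_\g/\g^4\to\infty$, so that $\Omega\to\infty$. Set
\[
\Psi_{0,\g}=e^{i\Omega t}(X_0+iV_0),\qquad \Psi_{1,\g}=e^{i\Omega t}(U+iR),\qquad B_\g(t)=\int_0^te^{i\Omega r}\dd W(r).
\]
Then $\Psi_\g=\Psi_{0,\g}+\Psi_{1,\g}$. By \eqref{linear} and \eqref{rem},
\begin{equation}\label{rot}
\mathrm d\Psi_{0,\g}=-e^{i\Omega t}QX_0\dd t+J\dd B_\g,\qquad \mathrm d\Psi_{1,\g}=e^{i\Omega t}Y\dd t .
\end{equation}

\medskip\noindent\emph{Tightness.}
Let $\varphi\in C_c^\infty$ be real. We have $\|Q\varphi\|_\infty\lesssim\|\varphi\|_{C^2}$. So \eqref{crude}, \eqref{D} and Lemma \ref{closure} give
\begin{equation}\label{drift}
\|(QX_0,\varphi)\|_2+\|(Y,\varphi)\|_{4/3}\lesssim\|\varphi\|_{C^2}.
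\end{equation}
By H\"older's inequality in time, the drift integrals in \eqref{rot}, tested against $\varphi$, have $\frac14$-H\"older norms that are bounded in expectation on compact intervals. The martingale $(B_\g,\varphi)$ has a uniformly Lipschitz bracket, and its jumps are $O(a^2/\e)$.

The initial values of $X_0$, $V_0$ and $U$ are controlled by \eqref{crude} and \eqref{D}. The energy balance gave no bound on $R$, but a quarter of a rotation provides one. Indeed $U(t)=\Re(e^{-i\Omega t}\Psi_{1,\g}(t))$, so at $t_*=\pi/(2\Omega)$
\[
U(t_*)=R(0)+\int_0^{t_*}\sin(\Omega r)Y(r)\dd r .
\]
Hence $\E|(R(0),\varphi)|\lesssim\|\varphi\|_{C^2}$.

We apply these bounds to a cutoff function times the Fourier modes of a large box. Since $\sum_k(1+|k|)^{-5}(1+|k|)^2<\infty$, the triple $(\Psi_{0,\g},\Psi_{1,\g},B_\g)$ is tight in the Skorokhod space with values in $H^{-5}_{\rm loc}$, and its limit points are continuous. We pass to a subsequence. By Skorokhod's representation theorem, we may assume that the triple converges to $(\Psi_0,\Psi_1,B)$ almost surely and locally uniformly in time. Put $\Psi=\Psi_0+\Psi_1$.

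\medskip\noindent\emph{The noise and the linear part.}
By \eqref{bracket} and \eqref{small}, the bracket matrix of the real and imaginary parts of $(B_\g,\varphi)$ is, up to $o(1)$ in $L^1$,
\[
2\|\varphi\|_{L^2}^2\int_0^t\begin{pmatrix}\cos^2\Omega r&\cos\Omega r\sin\Omega r\\ \cos\Omega r\sin\Omega r&\sin^2\Omega r\end{pmatrix}\dd r .
\]
This tends to $t\|\varphi\|_{L^2}^2$ times the identity. The martingale properties pass to the limit, because all moments of $(B_\g,\varphi)$ are bounded. By L\'evy's theorem, $B$ is a complex cylindrical Wiener process for the filtration of the limiting triple.

We use the following form of the Riemann--Lebesgue lemma: if $f_\g$ converges locally uniformly to a continuous function, then $\int_0^te^{in\Omega r}f_\g(r)\dd r\to0$ for every integer $n\ne0$. Since $e^{i\Omega t}X_0=\frac12(\Psi_{0,\g}+e^{2i\Omega t}\overline{\Psi_{0,\g}})$ and $Q\varphi\to(1-\Delta)\varphi$, the first equation in \eqref{rot} becomes
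\[
\mathrm d\Psi_0=\tfrac12(\Delta-1)\Psi_0\dd t+\mathrm dB .
\]
The law of $(\Psi_{0,\g},\Psi_{1,\g})$ is invariant under time shifts by multiples of $2\pi/\Omega$, and this spacing tends to zero. So $(\Psi_0,\Psi_1)$ is stationary.

\medskip\noindent\emph{Regularity of the remainder.}
In the same way, $e^{i\Omega t}U\to\frac12\Psi_1$ as a space-time distribution. Use weak lower semicontinuity of the $L^4$ and $L^2$ norms, Fatou's lemma, \eqref{D} and the first bound in \eqref{shift}. On any bounded space-time set they give
\[
\E\iint|\Psi_1|^4\lesssim1,\qquad \E\iint|\Psi_1(\cdot+h)-\Psi_1|^2\lesssim|h|^2 .
\]
Hence $\Psi_1$ belongs locally to $L^2_tH^1_x\cap L^4_{t,x}$.

\medskip\noindent\emph{The nonlinear term.}
By \eqref{exact},
\[
(\Psi_\g(t)-\Psi_\g(0),\varphi)=\int_0^te^{i\Omega r}\Bigl[-\bigl(X,\e^{-2}(1-J)\varphi\bigr)+(F,J\varphi)\Bigr]\dd r+(B_\g(t),J\varphi).
\]
By Lemma \ref{closure} and stationarity, we may replace $F$ with $F_K$, making an $L^1$ error that vanishes as $\g\to0$ and then $K\to\infty$.

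For fixed $K$, we have $\Pi_KX=\Re(e^{-i\Omega t}\Pi_K\Psi_\g)$, and $\Pi_K\Psi_\g\to\Pi_K\Psi$ locally uniformly in space and time. Thus $e^{i\Omega t}F_K$ is a trigonometric polynomial in $\Omega t$ with convergent coefficients. Only its constant term survives in the limit, and this term tends to
\[
\tfrac A2\,\Pi_K\Psi-\tfrac18\bigl(|\Pi_K\Psi|^2-4c_K\bigr)\Pi_K\Psi .
\]
The linear term tends to $\frac12\int_0^t(\Psi,\Delta\varphi)\dd r$. Letting $K\to\infty$, we find that $\Psi$ satisfies \eqref{limit}. This proves (i).

\medskip\noindent\emph{Identification on the torus.}
Let $\ell<\infty$. By Proposition \ref{unique} in the Appendix, all stationary solutions of \eqref{limit} have the same law, that of the reversible process with marginal $\mu$. This proves (ii). \qed

\begin{rem}
The scale $\alpha\asymp\g^4$ is where the limit changes. If $\Omega$ tends to a finite positive value, then Section 3, Lemma \ref{closure} and the tightness argument hold unchanged, and there is nothing to average. Every limit point of $(X,V)$ is then a stationary solution of \eqref{vdp}, with $\wick{X^3}=\lim_K\bigl((\Pi_KX)^3-3c_K\Pi_KX\bigr)$.
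\end{rem}

\section{Conclusions}

The spin system has only the symmetry $(s,\lambda)\mapsto(-s,-\lambda)$ besides those of the lattice, and it violates detailed balance. At the onset of oscillations, the phase of the collective rhythm supplies a continuous symmetry, and the dynamics of the amplitude is a noisy gradient flow. The critical steady state is therefore an explicit equilibrium field theory, the same for all $\alpha\gg\g^4$.

Our results concern the critical window and the limit $\g\to0$. They do not decide whether time-periodic states exist on $\Z^2$ at fixed $\g$. Theorem \ref{amplitude} only bounds their amplitude, and physical arguments suggest that there are none \cite{DZAD}. On the whole plane we characterize the limit points as solutions of \eqref{limit}, but we do not prove that they are unique. We have not treated the Brownian noise that \cite{DFR} allows in the local fields. Dimension three, where the $O(2)$ field has long-range order at low temperature, would require a second renormalization and is left open.

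\appendix
\section{Stationary solutions on the torus}

Let $\ell<\infty$, and let $\mathcal C^{-\kappa}$ be the H\"older--Besov space with a small $\kappa\in(0,1/6)$. We use the following known facts. For one component, see \cite{DD,TW}. For the $O(n)$ model, see \cite[Sections 2 and 5]{SSZZ}.

\begin{itemize}
\item[(a)] The Wick monomials of the stationary linear solution $\Psi_0$ belong to $C([0,t_0];\mathcal C^{-\kappa})$ for every $t_0$. They are the limits in probability, in $L^p([0,t_0];\mathcal C^{-\kappa})$ for every $p<\infty$, of the Wick monomials of $\Pi_K\Psi_0$.
\item[(b)] For each initial condition in $\mathcal C^{-\kappa}$, equation \eqref{limit} has a unique global solution in the sense of Da Prato and Debussche. It has the form $\Psi_0+w$, where $w$ is the mild solution of
\begin{equation}\label{shifted}
\partial_tw=\tfrac12(\Delta+A)w+\tfrac12(1+A)\Psi_0-\tfrac18\bigl(|w|^2w+\mathcal W(w)\bigr),
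\end{equation}
\[
\mathcal W(w)=2|w|^2\Psi_0+w^2\overline{\Psi_0}+2w\,\wick{|\Psi_0|^2}+\overline w\,\wick{\Psi_0^2}+\wick{|\Psi_0|^2\Psi_0}.
\]
The difference between $w$ and the heat flow of $w(0)$ is bounded in $C^1(\T)$ on bounded time intervals.
\item[(c)] These solutions form a Markov process which is reversible for $\mu$ and has no other invariant law. Uniqueness also follows from the strong Feller property \cite{HM}, since $\mu$ has full support.
\end{itemize}

\begin{proposition}\label{unique}
Every stationary solution of \eqref{limit} in the sense of Section 2.2 has the law of the Markov process in (c) started from $\mu$.
\end{proposition}

\begin{proof}
Let $\mathcal X=L^2([0,t_0];H^1)\cap L^4([0,t_0]\times\T)$. We need two estimates:
\begin{align}
\int_0^{t_0}|(\Xi,f_1f_2f_3)|\dd t&\lesssim\|\Xi\|_{L^6_t\mathcal C^{-\kappa}}\prod_i\|f_i\|_{\mathcal X},\label{tri1}\\
|(\Xi,f_1f_2f_3)|&\lesssim\|\Xi\|_{\mathcal C^{-\kappa}}\prod_i\|f_i\|_{H^{1/2}}.\label{tri2}
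\end{align}
Both follow from the dyadic decomposition in Lemma \ref{pair}, now with the continuum heat semigroup, for which $\|S_\delta\Xi\|_\infty\lesssim\delta^{-\kappa}\|\Xi\|_{\mathcal C^{-\kappa}}$. For \eqref{tri1}, an increment of $f_i$ over distance $h$ has norm $O(|h|^{1/3}\|f_i\|_{\mathcal X})$ in $L^3_{t,x}$, and the other two factors are bounded in $L^4_{t,x}$. For \eqref{tri2}, the increment has norm $O(|h|^{1/6}\|f_i\|_{H^{1/2}})$ in $L^3$, and the other two factors are bounded in $L^3$. In both cases we interpolate between $L^2$ and $L^4$, using $H^{1/2}\subset L^4$ in the second.

Let $\Psi=\Psi_0+\Psi_1$ be a stationary solution. We have $\Pi_K\Psi_1\to\Psi_1$ in $\mathcal X$. By (a) and \eqref{tri1}, the limit defining $\wick{|\Psi|^2\Psi}$ equals $|\Psi_1|^2\Psi_1+\mathcal W(\Psi_1)$. So $\Psi_1$ solves \eqref{shifted} in the sense of distributions.

Since $\Psi_1(t)\in H^1$ for almost every $t$, stationarity gives $\Psi_1(0)\in H^1\subset\mathcal C^{-\kappa}$ almost surely. Let $w$ be the solution in (b) with $w(0)=\Psi_1(0)$. It also belongs to $\mathcal X$.

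Put $u=\Psi_1-w$. By \eqref{tri1}, $\partial_tu$ lies in the dual of $\mathcal X$, so we may test the equation for $u$ against $u$. The cubic term has a favorable sign, because $z\mapsto|z|^2z$ is monotone on $\mathbb C$. By \eqref{tri2}, with a finite random constant $C$,
\[
\frac{\mathrm d}{\mathrm dt}\|u\|_{L^2}^2+\|\nabla u\|_{L^2}^2\le C\bigl(1+\|\Psi_1\|_{H^{1/2}}+\|w\|_{H^{1/2}}\bigr)\|u\|_{H^{1/2}}^2 .
\]
Now use $\|u\|_{H^{1/2}}^2\le\|u\|_{L^2}\|u\|_{H^1}$ and Young's inequality. The squared $H^{1/2}$ norms of $\Psi_1$ and $w$ are integrable in time, so Gronwall's lemma gives $u=0$.

Thus $\Psi$ is the Da Prato--Debussche solution with initial condition $\Psi(0)$, which is independent of $B$. By stationarity the law of $\Psi(0)$ is invariant, and by (c) it equals $\mu$.
\end{proof}

\end{document}
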